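\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathcal R}
\newcommand{\MM}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Power growth of Sobolev norms on $\R\times\T^2$]{Power growth of Sobolev norms for the cubic Schr\"odinger equation on product spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the defocusing cubic Schr\"odinger equation on $\R\times\T^2$, with or without a smooth convolution potential. For a dense set of smooth initial data, every Sobolev norm $H^s$, $s>1$, is bounded below by a positive power of $t$ at all large times. For generic smooth data the same bound holds along a sequence of times. In a given space $H^s$, these results persist for all potentials whose Fourier coefficients decay at a sufficiently high polynomial rate, including nonresonant ones. The cascade is produced by collisions of wave packets governed by the Maxwell--Bloch system.
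\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivation and backgrounds}
For the defocusing cubic Schr\"odinger equation, mass and energy control the $H^1$ norm of a solution but not its higher Sobolev norms. These norms measure the transport of energy to small scales. On a given manifold, one asks which of the following holds:
\begin{itemize}
\item[$(i)$] every smooth solution is bounded in every $H^s$;
\item[$(ii)$] some smooth solution is unbounded in some $H^s$;
\item[$(iii)$] some smooth solution grows in some $H^s$ like a positive power of $t$.
\end{itemize}
On $\T^2$, polynomial upper bounds go back to Bourgain \cite{B96} and Staffilani \cite{St}. Bourgain \cite{B00} asked whether unbounded orbits exist, and conjectured that the growth is always $O(t^\eps)$. Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} obtained arbitrarily large finite growth. Guardia and Kaloshin \cite{GK} estimated the time it takes, and Guardia \cite{G} added a convolution potential. Recently Chen \cite{C} constructed solutions whose $H^s$ norm tends to infinity. The note \cite{N} announces $(iii)$ on $\T^2$, with the sharp exponent $s-1$ approached along a sequence of times.

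\medskip
On $\R\times\T^d$ the waves can escape along the line, and the known growth is far slower. Hani, Pausader, Tzvetkov and Visciglia \cite{HPTV} proved that small, smooth, spatially localized solutions follow the resonant system of $\T^d$ in the time variable $\pi\ln t$. For $d\geq2$ and $s\geq30$ they deduced $(ii)$, with
\[
\|U(t_k)\|_{H^s}\gtrsim\exp\big(c(\log\log t_k)^{1/2}\big)\quad\text{for some }t_k\to+\infty .
\]
To our knowledge this is the best published lower bound on $\R\times\T^2$. The upper bounds are polynomial: Zhao and Zheng \cite{ZZ} proved $\|U(t)\|_{H^2}\lesssim t^{1+\eps}$; see also \cite{DDMYY}. The results on $\T^2$ do not close this gap, since a solution independent of the Euclidean variable has infinite mass.

Gr\'ebert, Paturel and Thomann \cite{GPT} showed that a generic convolution potential suppresses the cascade of \cite{HPTV}: small, localized and very regular solutions then have bounded Sobolev norms. Camps and Staffilani \cite{CS} proved a similar result for Diophantine tori. With two Euclidean directions, small solutions scatter \cite{TV}.

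\medskip
We prove that $(iii)$ holds on $\R\times\T^2$, for all $s>1$ at once and for generic smooth data. The proof does not use modified scattering, and it uses the Euclidean direction to speed up the cascade. We superpose long wave packets which travel along $\R$ at different small speeds and are arranged in generations. When one generation overtakes the next, it hands over almost all of its high-frequency energy, and the transverse frequency is multiplied by $\sqrt2$. Each generation is about half as long and half as fast as the previous one, so all collisions last equally long. The frequency $N$ is therefore reached after only $O(\log N)$ nonlinear time units, and Gronwall's lemma loses only a power of $N$.

Generations of resonant rectangles come from \cite{CKSTT}, and trees of right triangles driven by a low mode appear in \cite{C}. Our approximation argument is multiphase geometric optics, as in \cite{CDS}. The use of Baire's theorem follows Hani \cite{H}. The reduction of the Maxwell--Bloch system to the sine-Gordon equation is classical \cite{La,LM}.

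\subsection{Statement of the result}
Let $\T^2=(\R/2\pi\Z)^2$. We consider
\begin{equation}\label{NLS}
i\partial_tU+\Delta U+V\star U=|U|^2U,\qquad U(0)=U_0,\qquad (x,y)\in\R\times\T^2 .
\end{equation}
The operator $V\star$ multiplies the mode $e^{ip\cdot y}$ by $\hat V_p$, where $(\hat V_p)_{p\in\Z^2}$ is real and bounded. The case $V=0$ is included.

Equation \eqref{NLS} is globally well posed in $H^1$ and preserves higher regularity. Its flow $\Phi_t$ is continuous on $H^1$, and it is bounded on bounded subsets of $H^2$, locally uniformly in $t$. For $V=0$ this follows from the local theory \cite[Proposition 6.1]{ZZ} and the conservation laws. The term $V\star U$ is a bounded linear perturbation in that theory, and mass and energy still control the $H^1$ norm.

Let $H^\infty=\bigcap_sH^s(\R\times\T^2)$, with its Fr\'echet topology.

\begin{theorem}\label{thm1}
There is a function $c:(1,\infty)\to(0,\infty)$, with $c(s)=c_0(s-2)$ for $s>2$, which has the following property. Let $V\in\mathcal C^\infty(\T^2)$. Then for every $U_0$ in a dense subset of $H^\infty$ and every $s>1$, the solution of \eqref{NLS} satisfies
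\begin{equation}\label{growth}
\|U(t)\|_{H^s}\geq t^{c(s)}
\end{equation}
for all sufficiently large $t$.
\end{theorem}

In particular, $U_0$ can be taken arbitrarily small in any given Sobolev norm. Power growth is also the typical behavior.

\begin{corollary}\label{cor}
Let $V\in\mathcal C^\infty(\T^2)$. For every $U_0$ in a residual subset of $H^\infty$ and every $s>1$, inequality \eqref{growth} holds along a sequence of times tending to $+\infty$.
\end{corollary}

For $V=0$, our solutions also solve the equation on $\R\times\T^d$ for every $d\geq2$, as functions independent of the extra variables. Thus $(iii)$ holds on all these manifolds.

The nonresonant potentials of \cite{GPT} have finite smoothness. They are drawn from a class $\mathcal W_m$ defined by $|\hat V_p|\lesssim(1+|p|)^{-m}$. Our next result covers every element of this class when $m$ is large.

\begin{theorem}\label{thm2}
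For every $s>1$ there is $m(s)$ with the following property. Assume that
\begin{equation}\label{decay}
|\hat V_p|\lesssim(1+|p|)^{-m}
\end{equation}
for some $m\geq m(s)$. Then \eqref{growth} holds at all large times for a dense set of $U_0\in H^s$, and along a sequence of times tending to $+\infty$ for a residual set of $U_0\in H^s$.
\end{theorem}

So removing the exact resonances does not by itself prevent the cascade. This is consistent with \cite{GPT}, where the data are localized in $x$ and $s$ is large in terms of the potential. Our data carry no weight in $x$, and $m$ is large in terms of $s$. We do not determine the optimal exponent $c(s)$, nor what happens for a nonresonant potential when $s$ is much larger than $m$.

All three statements follow from one finite-time construction. We write $\Pi_R$ for the projection onto the modes $e^{ip\cdot y}$ with $|p|\geq R$.

\begin{proposition}\label{main}
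Let $r>1$. There are $\kappa,\delta,m_0>0$, depending only on $r$, with the following property. If \eqref{decay} holds with $m=m_0$, then for every large $T$ there is $G_T\in H^\infty$ such that
\begin{equation}\label{lower}
\|\Pi_{(2T)^\kappa}\Phi_tG_T\|_{L^2}\geq2T^{-\kappa r},\qquad T\leq t\leq2T .
\end{equation}
Moreover, for every $s\geq0$ and every $m\geq m_0$ for which \eqref{decay} holds,
\begin{equation}\label{small}
\|G_T\|_{H^s}\lesssim_{s,m,V}T^{-\delta+3s/m}.
\end{equation}
\end{proposition}

\subsection{Notations}
We identify $\R^2$ with $\C$ and write $n\cdot n'$ for the Euclidean scalar product. The letters $P,P',Q$ denote wave packets. A packet $P$ has a generation $k(P)$, a velocity $v_P$, and an envelope $A_P=(A_P(n))_{n\in\Z^2}$ which depends on the slow variables $(\tau,X)$. We set $D_P=\partial_\tau+v_P\partial_X$. Implicit constants never depend on the index $J$ of the last generation.

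\section{Structure of the nonlinearity}
The envelopes will solve the resonant system
\begin{equation}\label{RS}
iD_PA_P(n)=\sum_{P'}(2-\delta_{PP'})\sum_{\substack{n_1-n_2+n_3=n\\(n_1-n_2)\cdot(n_3-n_2)=0}}A_{P'}(n_1)\overline{A_{P'}(n_2)}A_P(n_3),\qquad n\in\Z^2 .
\end{equation}
This section deduces our results from the following statement, which is proved in Section~\ref{secRS}.

\begin{proposition}\label{cascade}
Fix $0<\theta<1/2$. For every $J\geq1$ there are four packets in each generation $k=0,\dots,J$, with $v_P=\theta^{k(P)}$, a time $\tau_*$ with $1\leq\tau_*\lesssim J$, and a smooth solution of \eqref{RS} on $[0,\infty)\times\R$ with the following properties.
\begin{enumerate}
\item[(a)] $A_P(n)=0$ for $n\notin S_P$. The sets $S_P$ are pairwise disjoint, have at most five points each, and lie in a ball $|n|\lesssim2^J$.
\item[(b)] Each point $(\tau,X)$ lies in the supports of at most two envelopes, and never of two from the same generation. Moreover $|A_P|\lesssim1$, and the support of $A_P(\tau,\cdot)$ has measure $\lesssim\theta^{k(P)}$.
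\item[(c)] $|\partial_{\tau,X}^\alpha A_P|\lesssim_\alpha e^{C_\alpha J}$ for $0\leq\tau\leq2\tau_*$.
\item[(d)] At $\tau=0$, only modes $|n|\lesssim J^3$ are present, and $|\partial_X^jA_P|\lesssim_j(J\theta^{-J})^j$.
\item[(e)] For all $\tau\geq\tau_*$,
\[
\sum_P\sum_{|n|\geq2^{(J-1)/2}}\int_\R|A_P(n)|^2\,dX\gtrsim\theta^J .
\]
\end{enumerate}
The constants may depend on $\theta$.
\end{proposition}

\subsection{Reduction to the resonant system}
\begin{proof}[Proof of Proposition \ref{main}]
Let $\Lambda$ be a large constant, depending only on $r$, and set
\[
\gamma=\frac{r-1}3,\quad\theta=2^{-1-\gamma},\quad J=\Big\lfloor\frac{\log_2T}\Lambda\Big\rfloor,\quad\nu=2^{-\gamma J},\quad\eps=\frac{\tau_*}T .
\]
We write $E_J$ for any positive quantity bounded by $Ce^{CJ}$, with $C$ depending only on $r$. Finitely many such quantities occur below. Since $\eps\lesssim J2^{-\Lambda J}$, we can fix $\Lambda$ so that $E_J\sqrt\eps\to0$ as $T\to\infty$ for all of them. We take $m_0=8\Lambda$.

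\medskip
$\bullet$ \emph{The potential.} Let $K\geq1$ be the least integer such that $|\hat V_p|\leq T^{-2}$ for $|p|\geq K$. Then $K\lesssim T^{2/m}$ whenever \eqref{decay} holds. Let $S=\bigcup_PS_P$. The set $S-S+S$ contains $S$ and has $O(J^3)$ points. Each of these points $n$ satisfies $|p_0+n|<K$ for at most one $p_0\in3K\Z\times\{0\}$. Hence there is $p_0\in\Z^2$ with
\begin{equation}\label{shift}
|p_0|\lesssim KJ^3,\qquad|\hat V_{p_0+n}|\leq T^{-2}\leq\eps^2\quad\text{for }n\in S-S+S .
\end{equation}
By the choice of $m_0$, we have $|p_0|\leq2^{J/2-2}$ for large $T$.

\medskip
$\bullet$ \emph{The approximate solution.} With $\xi_P=\nu v_P/2$, define
\begin{gather*}
W_{P,n}=\exp i\big(\xi_Px+(p_0+n)\cdot y-(\xi_P^2+|p_0+n|^2)t\big),\\
U_1=\sqrt\eps\sum_{P,n}A_P(n)\big(\eps t,\eps x/\nu\big)\,W_{P,n},\qquad G_T=U_1(0).
\end{gather*}
Then
\begin{equation}\label{lin}
(i\partial_t+\Delta)U_1=\eps^{3/2}\sum_{P,n}\big(iD_PA_P(n)+\eps\nu^{-2}\partial_X^2A_P(n)\big)W_{P,n}.
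\end{equation}
The cubic term $|U_1|^2U_1$ is a sum of terms $\eps^{3/2}A_1\overline{A_2}A_3\,W_1\overline{W_2}W_3$, where the index $j$ stands for $(P_j,n_j)$. We have $(i\partial_t+\Delta)(W_1\overline{W_2}W_3)=-\omega W_1\overline{W_2}W_3$, with
\[
\omega=\frac{\nu^2}2(v_{P_1}-v_{P_2})(v_{P_3}-v_{P_2})+2(n_1-n_2)\cdot(n_3-n_2).
\]
The first summand has modulus less than $1$, and the second is an even integer. So either both vanish, or $|\omega|\geq\nu^2\theta^{2J}/2$.

If $\omega=0$ and $A_1\overline{A_2}A_3\neq0$, then $P_2\in\{P_1,P_3\}$ by (b). By \eqref{RS}, the terms with $\omega=0$ therefore add up exactly to the terms $iD_PA_P(n)$ in \eqref{lin}. The other terms are removed by the corrector
\[
U_2=-\eps^{3/2}\sum_{\omega\neq0}\omega^{-1}A_1\overline{A_2}A_3\,W_1\overline{W_2}W_3 .
\]
Set $U_a=U_1+U_2$ and $\mathcal E=(i\partial_t+\Delta+V\star)U_a-|U_a|^2U_a$. The terms left in $\mathcal E$ are:
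\begin{itemize}
\item[--] the term with $\partial_X^2$ in \eqref{lin};
\item[--] the terms where a derivative falls on an envelope in $U_2$;
\item[--] the cubic terms which contain $U_2$;
\item[--] the term $V\star U_a$.
\end{itemize}
By (a), (c) and \eqref{shift}, each of them is bounded by $E_J\eps^{5/2}$, together with its first two spatial derivatives. Their support in $x$ has measure $\lesssim\nu/\eps$. Hence
\begin{equation}\label{res}
\|\mathcal E(t)\|_{H^2}\leq E_J\eps^2,\qquad\|U_2(t)\|_{H^2}\leq E_J\eps,\qquad0\leq t\leq2T .
\end{equation}

\medskip
$\bullet$ \emph{Stability.} Let $N=2^J$ and $\|w\|_*^2=\sum_{|\alpha|\leq2}N^{-2|\alpha|}\|\partial^\alpha w\|_{L^2}^2$. The linear flow preserves this norm, and $\|fg\|_*\lesssim N^4\|f\|_*\|g\|_*$ because $H^2$ is an algebra. By (a) and (b), at most ten terms of $U_1$ are present at any point. Thus
\[
N^{-|\alpha|}\|\partial^\alpha U_a\|_{L^\infty}\lesssim\sqrt\eps,\qquad|\alpha|\leq2,
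\]
with a constant independent of $J$. Let $w=\Phi_tG_T-U_a$, so that $w(0)=-U_2(0)$. As long as $N^4\|w\|_*\leq\sqrt\eps$, Duhamel's formula gives
\[
\|w(t)\|_*\leq\|w(0)\|_*+\int_0^t\big(C\eps\|w\|_*+\|\mathcal E\|_*\big)\,dt' .
\]
Since $\eps T=\tau_*\lesssim J$, Gronwall's lemma and \eqref{res} yield $\|w(t)\|_*\leq E_J\eps$ for $t\leq2T$. This improves the bootstrap assumption, so
\begin{equation}\label{approx}
\|\Phi_tG_T-U_1(t)\|_{L^2}\leq E_J\eps,\qquad0\leq t\leq2T .
\end{equation}

\medskip
$\bullet$ \emph{Conclusion.} The terms of $U_1$ have distinct frequencies in $y$. By (e), \eqref{approx} and the bound on $p_0$,
\[
\|\Pi_{2^{J/2-2}}\Phi_tG_T\|_{L^2}\gtrsim(\nu\theta^J)^{1/2}=2^{-(1+2\gamma)J/2},\qquad T\leq t\leq2T .
\]
As $1+2\gamma<r$, we can choose $\kappa$ with $\frac{1+2\gamma}{2\Lambda r}<\kappa<\frac1{2\Lambda}$. Then \eqref{lower} holds for large $T$.

By (d), an $x$-derivative of $G_T$ costs a factor $\nu+\eps\nu^{-1}J\theta^{-J}\lesssim1$, and a $y$-derivative costs $O(KJ^3)$. With (b), we get $\|G_T\|_{H^s}\lesssim_s\sqrt\nu\,(KJ^3)^s$. This gives \eqref{small} with $\delta=\gamma/(2\Lambda)$.
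\end{proof}

\subsection{Superposition of distant solutions}
We write $G^z(x,y)=G(x-z,y)$.

\begin{lemma}\label{glue}
Let $F,G\in H^2$ and $T,\eps_1>0$. If $z$ is large enough, then for all $t\in[0,T]$ and $R\geq0$,
\[
\|\Pi_R\Phi_t(F+G^z)\|_{L^2}\geq\max\big(\|\Pi_R\Phi_tF\|_{L^2},\|\Pi_R\Phi_tG\|_{L^2}\big)-\eps_1 .
\]
\end{lemma}

\begin{proof}
Let $u=\Phi_tF$, $v=\Phi_tG$ and $w=\Phi_t(F+G^z)-u-v^z$. On $[0,T]$ these functions are bounded in $H^2\subset L^\infty$, uniformly in $z$. Hence
\[
\|w(t)\|_{L^2}\lesssim\int_0^t\big(\|w\|_{L^2}+\|uv^z\|_{L^2}\big)\,dt' .
\]
The trajectories of $u$ and $v$ over $[0,T]$ are compact in $L^2\cap L^4$. So $\|uv^z\|_{L^2}\to0$, and hence $\|w\|_{L^2}\to0$, uniformly in $t$ as $z\to\infty$. For the same reason,
\[
|\langle\Pi_Ru,\Pi_Rv^z\rangle|\leq\int_\R\|u\|_{L^2_y}\|v^z\|_{L^2_y}\,dx\longrightarrow0
\]
uniformly in $t$ and $R$. The lemma follows.
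\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $r_j=1+1/j$, and let $\kappa_j$, $\delta_j$, $G_{j,T}$ be given by Proposition \ref{main} for $r=r_j$. Since $V$ is smooth, \eqref{small} gives $\|G_{j,T}\|_{H^s}\lesssim_{j,s}T^{-\delta_j/2}$ for every $s$.

Fix $F_0\in H^\infty$, $s_1\geq1$ and $\eps_1>0$. For each $j\geq1$, choose $l_j$ so large that Proposition \ref{main} applies to all $T\geq2^{l_j}$ and
\[
\sum_{l\geq l_j}\|G_{j,2^l}\|_{H^{s_1+j}}\leq2^{-j}\eps_1 .
\]
List the pairs $(j,T)$, with $T=2^l$ and $l\geq l_j$, in a sequence. Let $G_n$ be the datum attached to the $n$-th pair, and define $F_n=F_{n-1}+G_n^{z_n}$. We choose $z_n$ so that, for each of the first $n$ pairs $(j,T)$,
\[
\min_{T\leq t\leq2T}\|\Pi_{(2T)^{\kappa_j}}\Phi_tF_n\|_{L^2}>\tfrac32T^{-\kappa_jr_j}.
\]
Lemma \ref{glue} makes this possible. Indeed, $F_{n-1}$ satisfies the first $n-1$ of these strict inequalities, and $G_n$ satisfies the last one by \eqref{lower}.

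The sequence $F_n$ converges in $H^\infty$ to some $U_0$ with $\|U_0-F_0\|_{H^{s_1}}\leq\eps_1$. By continuity of the flow,
\begin{equation}\label{tail}
\|\Pi_{t^{\kappa_j}}\Phi_tU_0\|_{L^2}>t^{-\kappa_jr_j}
\end{equation}
for every $j$ and all $t\geq2^{l_j}$. Given $s>1$, let $j$ be the least integer with $r_j<s$. Then \eqref{tail} implies \eqref{growth} with $c(s)=\kappa_j(s-r_j)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For $j,n\geq1$, consider the set of $U_0\in H^\infty$ which satisfy \eqref{tail} for some $t\geq n$. It is open, and we have just shown that it is dense. The intersection of these sets is the required residual set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Use only the index $j$ attached to $s$ above, and set $m(s)=\max(m_0,6s/\delta_j)$, where $m_0$ corresponds to $r_j$. Then $\|G_{j,T}\|_{H^s}\lesssim T^{-\delta_j/2}$. The two previous proofs apply in $H^s$, starting from the dense set of $F_0\in H^\infty$.
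\end{proof}

\section{The resonant system}\label{secRS}
We now prove Proposition \ref{cascade}.

\subsection{The frequency sets}
A packet is a pair $P=(k,j)$ with $0\leq k\leq J$, $j\in\Z/8\Z$ and $j\equiv k\pmod2$. We attach to it a direction, a high mode and a low mode:
\[
e_P=e^{i\pi j/4},\qquad p_P=2^{k/2}e_P,\qquad q_P=\zeta_Pe_P .
\]
The parameter $\zeta_P$ lies in $\Z$ for even $k$ and in $\sqrt2\,\Z$ for odd $k$, so that $p_P,q_P\in\Z^2$.

For $k\geq1$, the \emph{parents} of $P$ are $P^\pm=(k-1,j\pm1)$, and $P$ is their \emph{child}. The two parents have orthogonal directions, and $p_P=p_{P^-}+p_{P^+}$. We define
\[
\RR_P=\{q_{P^-},p_{P^-}\}+\{q_{P^+},p_{P^+}\},\qquad S_P=\RR_P\cup\{q_P\}.
\]
Thus $\RR_P$ is a rectangle. It has the low vertex $n_P=q_{P^-}+q_{P^+}$, opposite to $p_P$. For $k=0$ we set $\RR_P=\{p_P\}$ and $S_P=\{p_P,q_P\}$.

\begin{lemma}\label{lattice}
One can choose $|\zeta_P|\lesssim J^3$ so that all the points just listed are distinct and the following holds. Let $P$ and $P'$ be equal or of different generations. Let $n_1,n_2\in S_{P'}$ and $n_3\in S_P$, with $n_1\neq n_2\neq n_3$. Then $(n_1-n_2)\cdot(n_3-n_2)=0$ exactly in these cases:
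\begin{enumerate}
\item $P'=P$, and $n_1,n_2,n_3$ are consecutive vertices of $\RR_P$;
\item $P'$ is a parent of $P$, $\{n_1,n_2\}=\{p_{P'},q_{P'}\}$, and $n_3-n_2\in\{p_Q,q_Q\}$, where $Q$ is the other parent of $P$;
\item $P'$ is a child of $P$, $[n_1,n_2]$ is a side of $\RR_{P'}$ parallel to $e_P$, and $n_2-n_3\in\{p_Q,q_Q\}$, where $Q$ is the other parent of $P'$.
\end{enumerate}
In each case $n_1-n_2+n_3\in S_P$.
\end{lemma}

\begin{proof}
The three cases clearly give right angles, with the fourth vertex in $S_P$. For the converse, regard the $\zeta_Q$ as independent real variables. The listed points are then pairwise distinct affine functions of these variables. Every such point $n$ satisfies
\begin{equation}\label{der}
\partial n/\partial\zeta_Q\in\{0,e_Q\}.
\end{equation}
We determine when the polynomial $(n_1-n_2)\cdot(n_3-n_2)$ vanishes identically.

Suppose first that $n_1-n_2=\pm(p_Q-q_Q)$, where $Q$ is $P'$ or a parent of $P'$. Then $n_3\cdot e_Q\equiv n_2\cdot e_Q$, and this is either $\zeta_Q$ or $|p_Q|$. If $n_3\cdot e_Q\equiv\zeta_Q$, then $n_3$ depends on $\zeta_Q$. So $n_3$ is $q_Q$ or lies in the rectangle of a child of $Q$.

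If $n_3\cdot e_Q\equiv|p_Q|$, then $n_3$ has a nonzero constant term, and there are two possibilities.
\begin{itemize}
\item[--] $n_3=p_{Q_1}+q_{Q_2}$ with $e_{Q_1}\perp e_{Q_2}$. Then $e_{Q_2}\perp e_Q$, which forces $Q_1=Q$.
\item[--] $n_3=p_{Q_1}$. The angle between $e_{Q_1}$ and $e_Q$ is then $0$ or $\pm\pi/4$, so $Q_1$ is $Q$ or a child of $Q$.
\end{itemize}
In all these situations, $n_3$ lies in $\{p_Q,q_Q\}$ or in the rectangle of a child of $Q$. Distinct packets of the same generation are excluded, so we are in case (1), (2) or (3).

It remains to treat the other pairs of points of $S_{P'}$, when $k(P')\geq1$. In the frame formed by the directions of the parents of $P'$,
\[
\RR_{P'}=\{\zeta_-,h\}\times\{\zeta_+,h\},\qquad q_{P'}=(\zeta,\zeta)/\sqrt2,
\]
where $h>0$ is constant and $\zeta_\pm,\zeta$ are three different variables. The remaining pairs are the two diagonals, and $q_{P'}$ with a vertex other than $p_{P'}$. For each of them, the two coordinates of $n_1-n_2$ are nonconstant, nonproportional affine functions. They are therefore coprime polynomials. Identical vanishing then forces $n_3-n_2=ic\,(n_1-n_2)$ for a real constant $c\neq0$. Differentiate in a variable $\zeta_Q$ on which $n_1-n_2$ depends. By \eqref{der}, the left side becomes parallel to $e_Q$, while the right side becomes $\pm ic\,e_Q$. This is a contradiction.

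Now multiply all the polynomials $(n_1-n_2)\cdot(n_3-n_2)$ which are not identically zero, and all the squared distances between distinct listed points. The product is a nonzero polynomial of degree $O(J^3)$. It cannot vanish on a grid with more points than its degree in each variable. This gives the $\zeta_P$.
\end{proof}

\subsection{First integrals and wellposedness}\label{secWP}
Let $0<\eta<1/2$ be a small parameter, and let $\lambda=(1-\theta)/(2\eta)$. We look for envelopes supported in $S_P$, of the form
\[
A_P(q_P)=e^{-ih_P}\lambda g_P,\qquad A_P|_{\RR_P}=e^{-ih_P}\eta\,b_P .
\]
Here $D_Ph_P=2\sum_{P'}|A_{P'}|^2$ and $h_P=0$ at $\tau=0$. We write $a_P=b_P(p_P)$ for the amplitude of the high mode.

For $k(P)\geq1$, identify $\C^{\RR_P}$ with $\C^2\otimes\C^2$. Each factor corresponds to a parent $Q$, with the vectors $(1,0)$ and $(0,1)$ standing for $q_Q$ and $p_Q$. Let $\mathsf T_Q$ act as $(u_0,u_1)\mapsto(0,u_0)$ on the factor of $Q$, and set
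\[
z_{P,Q}=\sum_{n\in\RR_P}b_P(n)\,\overline{(\mathsf T_Qb_P)(n)} .
\]
Assume that packets of the same generation have disjoint supports. By Lemma \ref{lattice}, the system \eqref{RS} is then equivalent to
\begin{equation}\label{red}
\begin{aligned}
iD_Pb_P&=(1-\theta)\sum_{Q\text{ parent}}\big(a_Q\overline{g_Q}\,\mathsf T_Q+\overline{a_Q}g_Q\mathsf T_Q^*\big)b_P\\
&\qquad+(1-\theta)\,g_P\sum_{P'\text{ child}}z_{P',P}\,\mathbf 1_{p_P}+\eta^2\,\mathcal C(b_P),\\
iD_Pg_P&=-\lambda^2|g_P|^2g_P+(1-\theta)\frac{\eta^2}{\lambda^2}\,a_P\sum_{P'\text{ child}}\overline{z_{P',P}} .
\end{aligned}
\end{equation}
Here $\mathbf 1_n$ is the basis vector of the mode $n$, and
\[
\mathcal C(b)(n)=-|b(n)|^2b(n)+2b(n')\overline{b(n^*)}b(n''),
\]
where $n',n''$ are the vertices adjacent to $n$ and $n^*$ is the opposite one. In generation $0$, only the first term of $\mathcal C$ is present. The phase $h_P$ has removed all interactions between nonadjacent generations.

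A direct computation from \eqref{red} gives the first integrals
\begin{equation}\label{mass}
D_P\big(\lambda^2|g_P|^2+\eta^2|b_P|^2\big)=0 .
\end{equation}
Moreover, $D_P|b_P|^2=0$ wherever $P$ does not meet one of its children. So the semilinear hyperbolic system \eqref{red} has a global smooth solution for all smooth compactly supported data. The support of each packet moves at its velocity $v_P$.

We now place the packets, in terms of a length $L>0$ fixed in the next subsection. Let $\Gamma=100(L+1)$. To the four packets of generation $k$ we assign the four numbers
\[
d_P=\Gamma(k+2)+l(L+1),\qquad l=0,1,2,3,
\]
and we set $\sigma_P=\tau-\theta^{-k}X-d_P$. Then $D_P\sigma_P=0$. The packet $P$ will be supported in the strip $-\eta\leq\sigma_P\leq L+\eta$.

\begin{lemma}\label{strips}
Strips of the same generation are disjoint, and no point lies in three strips. Strips of generations $k$ and $k+1$ meet only at times in
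\[
I_k=[\tau_k,\tau_k+\Gamma/5],\qquad\tau_k=\Gamma\Big(k+2-\frac\theta{1-\theta}-\frac1{10}\Big)>0 .
\]
\end{lemma}

\begin{proof}
The first claim is clear. In a strip of generation $k$, the number $y_k=\tau-\theta^{-k}X-\Gamma(k+2)$ lies in $[-1,4(L+1)]$. This interval has length at most $\Gamma/20$. If a point lies in strips of generations $k_1<k_2<k_3$, then both quotients
\[
-X\,\frac{\theta^{-k_2}-\theta^{-k_1}}{k_2-k_1},\qquad-X\,\frac{\theta^{-k_3}-\theta^{-k_2}}{k_3-k_2}
\]
lie in $[\frac{19}{20}\Gamma,\frac{21}{20}\Gamma]$. This is impossible, since their ratio is at least $\theta^{-1}>2$.

Finally, if $k(Q)=k$ and $k(P)=k+1$, then eliminating $X$ gives
\begin{equation}\label{meet}
(1-\theta)\tau=(d_Q+\sigma_Q)-\theta(d_P+\sigma_P).
\end{equation}
Hence $|\tau-\tau_k-\Gamma/10|=|y_k-\theta y_{k+1}|/(1-\theta)\leq\Gamma/10$.
\end{proof}

\subsection{The Maxwell--Bloch system}
As $\eta\to0$, a collision between a parent and a child is described by the following system. For $a\in L^1(0,L)$, let $\psi[a]=(\psi_0,\psi_1)$ solve
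\[
i\partial_\sigma\psi_0=\bar a\,\psi_1,\qquad i\partial_\sigma\psi_1=a\,\psi_0,\qquad\psi(0)=(1,0),
\]
and put $\NN(a)=\overline{\psi_0}\psi_1$. The propagator of this equation is unitary. So $|\psi[a]|=1$ and $\|\psi[a]-\psi[\tilde a]\|_{L^\infty}\leq\|a-\tilde a\|_{L^1}$. Therefore the equation
\[
i\partial_\mu a=\NN(a)
\]
has a globally Lipschitz vector field on $L^1(0,L)$. We denote its flow by $\MM_\mu$, and define
\[
\Theta_a(\mu)=\psi_1[\MM_\mu a](L),\qquad0\leq\mu\leq1 .
\]
Then $|\Theta_a|\leq1$, the function $\Theta_a$ is $L$-Lipschitz, and $\|\Theta_a-\Theta_{\tilde a}\|_{L^\infty}\leq e^{2L}\|a-\tilde a\|_{L^1}$.

In the language of optics, $a$ is a pulse crossing a medium of two-level atoms, and $\Theta_a(\mu)$ is the excited amplitude left at depth $\mu$. The next lemma provides a pulse which inverts almost the whole medium and wastes almost no energy. It is what allows us to reach every $s>1$.

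\begin{lemma}\label{pulse}
For every $\eps_0\in(0,1)$ there are $L>0$ and $a_*\in\mathcal C_c^\infty(0,L)$ such that
\[
\|a_*\|_{L^2}^2\leq1+\eps_0,\qquad\int_0^1\big(1-|\Theta_{a_*}(\mu)|^2\big)\,d\mu\leq\eps_0 .
\]
\end{lemma}

\begin{proof}
If $\varphi(\sigma,\mu)$ is real and solves
\[
\partial_\sigma\partial_\mu\varphi=-\sin\varphi,\qquad\varphi(0,\mu)=0,
\]
then $a=\frac12\partial_\sigma\varphi$ satisfies $\psi[a]=(\cos\frac\varphi2,-i\sin\frac\varphi2)$ and $i\partial_\mu a=\NN(a)$.

We prescribe the \emph{outgoing} pulse. Let $\ell$ be large and $u(\sigma)=\pi\min(\sigma/\ell,1)$. Define $\varphi$ on $[0,\ell^2]\times[0,1]$ by Picard iteration in
\[
\varphi(\sigma,\mu)=u(\sigma)+\int_0^\sigma\!\!\int_\mu^1\sin\varphi .
\]
It satisfies the two conservation laws
\[
\partial_\sigma\big(\tfrac12\varphi_\mu^2\big)=\partial_\mu\cos\varphi,\qquad\partial_\mu\big(\tfrac12\varphi_\sigma^2\big)=\partial_\sigma\cos\varphi .
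\]
Integrate the first over $[0,\ell^2]\times[\mu,1]$ and use $\varphi_\mu(0,\cdot)=0$. For every $\mu$, this gives
\[
\int_0^{\ell^2}\big(1+\cos\varphi(\sigma,\mu)\big)\,d\sigma\leq\int_0^{\ell^2}(1+\cos u)\,d\sigma\leq2\ell .
\]
Hence there is $L\in(0,\ell^2]$ with $\int_0^1\cos^2\big(\varphi(L,\mu)/2\big)\,d\mu\leq1/\ell$.

Next, integrate the second law over $[0,L]\times[0,1]$. The incoming pulse $a=\frac12\varphi_\sigma(\cdot,0)$ then satisfies
\[
\|a\|_{L^2(0,L)}^2=\frac14\int_0^L(u')^2\,d\sigma+\int_0^1\sin^2\frac{\varphi(L,\mu)}2\,d\mu\leq\frac{\pi^2}{4\ell}+1 .
\]
Since $|\Theta_a(\mu)|=|\sin(\varphi(L,\mu)/2)|$, it suffices to take $\ell$ large and approximate $a$ in $L^2$ by a test function.
\end{proof}

Since $\theta<1/2$, we can fix $\eps_0$ with
\begin{equation}\label{margin}
\theta(1+\eps_0)<\tfrac12-5\eps_0 .
\end{equation}
We take $L$ and $a_*$ from Lemma \ref{pulse}; note that $a_*\neq0$. We then fix $0<\delta_0<\frac12\|a_*\|_{L^1}$ such that
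\begin{equation}\label{robust}
\|a-a_*\|_{L^1}\leq\delta_0\quad\Longrightarrow\quad\int_0^1\big(1-|\Theta_a|^2\big)\,d\mu\leq2\eps_0 .
\end{equation}

The following lemma prevents errors from accumulating over the generations. For $f\in\mathcal C_c^\infty(0,L)$ we write $\mu_f(\sigma)=\theta\int_\sigma^L|f|^2$.

\begin{lemma}\label{seed}
There is a finite set $\mathcal F\subset\mathcal C_c^\infty(0,L)$ with the following property. Let $\Theta:[0,\frac12]\to\C$ be $2L$-Lipschitz, with $|\Theta|\leq1$ and $\int_0^{1/2}|\Theta|^2\geq\frac12-4\eps_0$. Then some $f\in\mathcal F$ satisfies
\[
\mu_f\leq\tfrac12,\qquad\|f\,\Theta(\mu_f)-a_*\|_{L^1}\leq\delta_0/2 .
\]
\end{lemma}

\begin{proof}
These functions $\Theta$ form a compact subset of $\mathcal C^0$. Smooth, nowhere vanishing, complex-valued functions are dense in $\mathcal C^0$. So finitely many such functions $\tilde\Theta$ approximate every $\Theta$ within a prescribed distance $\delta_1$. For small $\delta_1$, each of them satisfies $\int_0^{1/2}|\tilde\Theta|^2\geq\frac12-5\eps_0$. By \eqref{margin}, the relation
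\[
\int_0^{\mu(\sigma)}|\tilde\Theta|^2=\theta\int_\sigma^L|a_*|^2
\]
then defines a smooth function $\mu:[0,L]\to[0,\frac12]$. Put $f=a_*/\tilde\Theta(\mu)$. Differentiating the relation shows that $\mu=\mu_f$. Hence
\[
\|f\,\Theta(\mu_f)-a_*\|_{L^1}\leq\delta_1\|f\|_{L^1}\leq\delta_1\big(L/2\theta\big)^{1/2},
\]
which is at most $\delta_0/2$ for small $\delta_1$.
\end{proof}

\subsection{Estimation of solutions to the resonant system}
Only $\eta$ remains to be fixed. Choose $\chi\in\mathcal C_c^\infty(-\eta,L+\eta)$ with $0\leq\chi\leq1$ and $\chi=1$ on $[0,L]$. Let $f_P\in\mathcal F$ be profiles to be selected. With $\sigma=\sigma_P$, $k=k(P)$ and $\beta_P(\sigma)=\lambda^2\theta(d_P+\sigma)/(1-\theta)$, define
\begin{align*}
g_P^0&=\chi(\sigma)\exp\Big(i\lambda^2\chi(\sigma)^2\Big(\tau-\frac{d_P+\sigma}{1-\theta}\Big)\Big),\\
b_P^0&=f_P(\sigma)\,e^{-2i\beta_P(\sigma)}\exp\big(i\eta^2|f_P(\sigma)|^2(\tau-\tau_{k-1})\big)\,\mathbf 1_{n_P}&&(k\geq1),\\
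b_P^0&=a_*(\sigma)\exp\big(i\eta^2|a_*(\sigma)|^2(\tau-\tau_0)\big)\,\mathbf 1_{p_P}&&(k=0).
\end{align*}
These functions solve \eqref{red} with the coupling terms omitted. We take their values at $\tau=0$ as initial data for \eqref{red}.

By Lemma \ref{strips}, a packet of generation $k$ meets its parents only during $I_{k-1}$, and its children only during $I_k$. Therefore:
\begin{itemize}
\item[--] $b_P=b_P^0$ up to time $\tau_{k-1}$ (up to time $\tau_0$ if $k=0$);
\item[--] $g_P=g_P^0$ and $|b_P|=|b_P^0|$ up to time $\tau_k$;
\item[--] up to time $\tau_k$, the functions $g_P,b_P$ with $k(P)\leq k$ do not depend on the profiles of later generations.
\end{itemize}
Let $w_P$ be the function $a_P$ at time $\tau_{k(P)}$, viewed as a function of $\sigma_P$. It is supported in $[0,L]$.

\begin{lemma}\label{step}
There is $\eta>0$, independent of $J$, for which the $f_P$ can be chosen so that $\|w_P-a_*\|_{L^1}\leq\delta_0$ for every $P$.
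\end{lemma}

\begin{proof}
In generation $0$ we have $w_P=a_*$. Assume the bound in generation $k<J$. We work on the time interval $I_k$, with $Q$ of generation $k$ and $P$ a child of $Q$. The constants in $O(\cdot)$ depend on $\theta$, $L$, $a_*$ and $\mathcal F$, but not on $\eta$, $k$, $J$ or the choice of the $f_P$.

\medskip
$\bullet$ \emph{The low mode of the parent.} We have $|b_P|=|f_P|$, so $z_{P,Q}=O(1)$. By \eqref{mass}, $g_Q=O(1)$. The first equation in \eqref{red} then gives $D_Q|b_Q|=O(1)$, so $b_Q=O(1)$ on $I_k$. Using \eqref{mass} again, we find $\lambda^2|g_Q|^2=\lambda^2\chi(\sigma_Q)^2+O(\eta^2)$. Thus
\[
iD_Qg_Q=-\lambda^2\chi(\sigma_Q)^2g_Q+O(\eta^2),
\]
and $g_Q=g_Q^0+O(\eta^2)$ on $I_k$. By \eqref{meet}, in the strip of $P$ this reads
\begin{equation}\label{anchor}
g_Q=e^{-i\beta_P(\sigma_P)}+O(\eta^2)\qquad\text{when }0\leq\sigma_Q\leq L .
\end{equation}

\medskip
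$\bullet$ \emph{One collision.} On the region $[-\eta,L+\eta]\times[0,L]$, use the coordinates $(\sigma,\sigma')=(\sigma_Q,\sigma_P)$. Then
\[
D_P=(1-\theta)\partial_\sigma,\qquad D_Q=-\frac{1-\theta}\theta\,\partial_{\sigma'} .
\]
No third packet is present in this region, so \eqref{red} becomes
\begin{equation}\label{goursat}
\begin{aligned}
i\partial_\sigma b_P&=\big(a_Q\overline{g_Q}\,\mathsf T_Q+\overline{a_Q}g_Q\mathsf T_Q^*\big)b_P+O(\eta^2),\\
-i\partial_{\sigma'}a_Q&=\theta\,g_Qz_{P,Q}+O(\eta^2).
\end{aligned}
\end{equation}
The child enters the region at $\sigma=-\eta$, and the parent enters at $\sigma'=L$. Write the factor of $Q$ first in $\C^2\otimes\C^2$. Suppose that $\mu_{f_P}\leq\frac12$, and that on entering
\begin{equation}\label{in}
b_P=(1,0)\otimes u(\sigma')+O(\eta),\qquad\|a_Q(\cdot,L)-\MM_{\mu_0}w_Q\|_{L^1(0,L)}=O(\eta),
\end{equation}
where $u(\sigma')\in\C^2$, $|u|=|f_P|$ and $\mu_0\in[0,\frac12]$.

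Let $a(\sigma')$ be the restriction of $a_Q(\cdot,\sigma')$ to $[0,L]$. The two layers of width $\eta$ outside $[0,L]$ change $b_P$ by $O(\eta)$. So \eqref{anchor} and the first equation in \eqref{goursat} give, for $0\leq\sigma\leq L$,
\[
b_P=\big(\psi_0[a],\,e^{i\beta_P}\psi_1[a]\big)\otimes u+O(\eta),\qquad g_Qz_{P,Q}=|f_P(\sigma')|^2\NN(a)+O(\eta).
\]
The second equation becomes $\partial_{\sigma'}a=i\theta|f_P|^2\NN(a)+O(\eta)$. Since $\mu_{f_P}'=-\theta|f_P|^2$, Gronwall's lemma in $L^1(0,L)$ yields
\begin{equation}\label{out1}
\|a(\sigma')-\MM_{\mu_0+\mu_{f_P}(\sigma')}w_Q\|_{L^1}=O(\eta),\qquad0\leq\sigma'\leq L .
\end{equation}
Consequently the child leaves the region with
\begin{equation}\label{out2}
b_P=u_Q\otimes u+O(\eta),
\end{equation}
where $u_Q(\sigma')$ is a unit vector with second component $e^{i\beta_P}\Theta_{w_Q}(\mu_0+\mu_{f_P})$.

\medskip
$\bullet$ \emph{One generation.} Outside the collisions, $a_Q$ and $b_P$ vary by $O(\eta^2)$ along their characteristics. By \eqref{meet}, each parent meets its children in order of decreasing $d_P$, and each child meets its parents in order of increasing $d_Q$. We therefore treat the four children in order of decreasing $d_P$.

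Consider a child $P$. For each of its parents $P^\pm$, set $\mu^\pm=0$ if $P$ is the first child that $P^\pm$ meets. Otherwise set $\mu^\pm=\mu_{f_{P'}}(0)$, where $P'$ is the other child of $P^\pm$, whose profile has already been chosen. In both cases $\mu^\pm\in[0,\frac12]$. By \eqref{out1}, the parent $P^\pm$ satisfies the second condition in \eqref{in} with $\mu_0=\mu^\pm$. Define
\[
\Theta(\mu)=\Theta_{w_{P^-}}(\mu^-+\mu)\,\Theta_{w_{P^+}}(\mu^++\mu),\qquad0\leq\mu\leq\tfrac12 .
\]
By \eqref{robust} and the induction hypothesis, $\int_0^{1/2}(1-|\Theta|^2)\leq4\eps_0$. We choose $f_P$ by applying Lemma \ref{seed} to this $\Theta$.

At time $\tau_k$ we have $b_P=f_Pe^{-2i\beta_P}(1,0)\otimes(1,0)$. So the first condition in \eqref{in} holds at the first collision of $P$. By \eqref{out2}, it also holds at the second, which acts on the other factor. After both collisions,
\[
b_P=f_Pe^{-2i\beta_P}\,u_{P^-}\otimes u_{P^+}+O(\eta).
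\]
Up to time $\tau_{k+1}$, this changes only by $O(\eta^2)$. Taking the component of $p_P$, we obtain $w_P=f_P\,\Theta(\mu_{f_P})+O(\eta)$. Thus
\[
\|w_P-a_*\|_{L^1}\leq\delta_0/2+O(\eta)\leq\delta_0,
\]
provided that $\eta$ is small, independently of $k$ and $J$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cascade}]
Fix $\eta$ and the $f_P$ as in Lemma \ref{step}, and set $\tau_*=\tau_J$. From now on, constants may depend on $\eta$. By Section \ref{secWP}, the corresponding envelopes $A_P$ solve \eqref{RS}.

Property (a) follows from Lemma \ref{lattice}, and (b) from Lemma \ref{strips} and \eqref{mass}. The initial modes are $q_P$, $n_P$, and the modes $p_P$ of generation $0$. Since $\mathcal F$ is finite and $d_P,\tau_k\lesssim J$, the formulas for $g_P^0$ and $b_P^0$ give (d).

For (c), differentiate \eqref{RS} $j$ times in $X$. By (a) and (b), only a bounded number of terms are nonzero at each point. Hence $M_j(\tau)=\max_P\|\partial_X^jA_P(\tau)\|_{L^\infty}$ satisfies
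\[
M_j(\tau)\leq M_j(0)+C_j\int_0^\tau\Big(M_j+\max_{l<j}M_l^3\Big)\,d\tau',
\]
with $C_j$ independent of $J$. Induction on $j$ and Gronwall's lemma give $M_j\lesssim_je^{C_j'J}$ for $\tau\leq2\tau_*$. Derivatives in $\tau$ are then bounded by means of the equation.

Finally, let $P$ be of generation $J$. It has no children, so $iD_Pb_P=\eta^2\mathcal C(b_P)$ for $\tau\geq\tau_*$. Let $n'=p_{P^-}+q_{P^+}$, which is a vertex adjacent to $p_P$. The formula for $\mathcal C$ gives
\[
D_P\big(|b_P(p_P)|^2+|b_P(n')|^2\big)=0 .
\]
Both $p_P$ and $n'$ have modulus at least $2^{(J-1)/2}$. The sum in (e) is therefore at least
\[
\eta^2\theta^J\|w_P\|_{L^2}^2\geq\eta^2\theta^J\,\frac{\|a_*\|_{L^1}^2}{4L},
\]
by Lemma \ref{step} and the choice of $\delta_0$. This proves (e).
\end{proof}

\end{document}
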